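\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\KL}[2]{D_{\mathrm{KL}}(#1\,\|\,#2)}
\newcommand{\Ren}[3]{D_{#1}(#2\,\|\,#3)}
\newcommand{\fl}[1]{\underline{#1}}
\newcommand{\hX}{\hat X}
\newcommand{\hpi}{\hat\pi}
\newcommand{\En}{\mathcal{E}}
\newcommand{\hEn}{\hat{\mathcal{E}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Wass}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}

\title{\bf Sharp Bounds for Discretization of Langevin Diffusions:\\
Optimal Rates with Only a Lipschitz Drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

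\begin{abstract}
We bound the KL divergence between a Langevin diffusion in $\R^d$ and its
Euler--Maruyama discretization with step size $\eta$. For every
$L$-Lipschitz drift and every initialization, the divergence at time $T$
is at most a universal constant times $\eta^2L^2(d+dLT+E)$, where $E$ is
the expected time integral of the squared drift. In the usual settings
this is $O(\eta^2dT)$. It improves the $O(\eta^2d^2T)$ bound of Mou,
Flammarion, Wainwright and Bartlett by a factor of $d$, and it removes the
second-order smoothness required by that bound and by its later
refinements. The bound has no logarithmic factors and is attained by
linear drifts. With one extra logarithm, it extends to R\'enyi
divergences. As a consequence, the unadjusted Langevin algorithm reaches
KL or R\'enyi error $\varepsilon$ in $\tilde O(\sqrt{d/\varepsilon})$ steps
for any log-smooth target that satisfies a log-Sobolev inequality.
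\end{abstract}

\section{Introduction}

Many algorithms for sampling and non-convex optimization are built on the
Langevin diffusion, the solution of the stochastic differential equation
\begin{align}\label{eq:sde}
  dX_t=b(X_t)\,dt+dB_t .
\end{align}
Here $b:\R^d\to\R^d$ is the drift and $B$ is a standard Brownian motion.
The choice $b=-\frac12\nabla U$ makes the density $\gamma\propto e^{-U}$
stationary. The simplest way to simulate the diffusion is the
Euler--Maruyama scheme
\begin{align}\label{eq:euler}
  \hX_{(k+1)\eta}=\hX_{k\eta}+\eta\,b(\hX_{k\eta})+\sqrt\eta\,\xi_k,
  \qquad k=0,1,2,\ldots,
\end{align}
with step size $\eta>0$ and independent standard Gaussian vectors $\xi_k$.
In sampling it is called the unadjusted Langevin algorithm (ULA). To
transfer a guarantee from the diffusion to the algorithm, one needs to
compare the laws $\pi_T$ and $\hpi_T$ of $X_T$ and $\hX_T$, with good
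dependence on the step size, the dimension and the time horizon.

Without contractivity, synchronous coupling loses a factor exponential in
$T$. The Kullback--Leibler (KL) divergence behaves better. For a Lipschitz
drift, Girsanov's theorem gives $\KL{\hpi_T}{\pi_T}=O(\eta dT)$, as in the
work of Dalalyan~\cite{Dal17}. Mou, Flammarion, Wainwright and
Bartlett~\cite{MFWB} obtained the right order in the step size, namely
$O(\eta^2d^2T)$, assuming in addition a Lipschitz Jacobian $\nabla b$,
dissipativity and a regular initial density. Altschuler and
Chewi~\cite{AC24} reduced the dimension dependence to $d$, up to
logarithms, for gradient drifts with
$|\nabla\Delta U|\lesssim1+|\nabla U|$. Both improvements use second
derivatives of the drift.

Recently, Pedrotti and Whalley~\cite{PW26} showed that for strongly convex
$U$, a Lipschitz gradient is enough for the stationary bias of ULA to be
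$O(\eta\sqrt d)$ in Wasserstein distance. Their proof relies on
contraction, reversibility and stationarity. This raises a question: is a
Lipschitz drift enough for an $O(\eta^2dT)$ bound in KL divergence, when
none of these three properties is available?

\paragraph{Our contributions:}
We show that it is. Theorem~\ref{thm:kl} bounds $\KL{\hpi_T}{\pi_T}$ for
any Lipschitz drift, gradient or not, and any initial law, including a
point mass. It has no logarithmic factors, and linear drifts attain it up
to a universal constant. Theorem~\ref{thm:renyi} extends the bound to
R\'enyi divergences, in both directions, with one extra logarithm. For
log-smooth targets with a log-Sobolev inequality, this lowers the mixing
time bound for ULA from $\tilde O(d/\varepsilon)$ to
$\tilde O(\sqrt{d/\varepsilon})$. Table~\ref{tab} gives a comparison.

The proof estimates the discretization error over blocks of many steps,
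within which it largely cancels. We prove the cancellation for Brownian
motion, in an exponential form that survives a change of measure. We then
remove the error of each block by a small drift during the next block, and
pay for this drift in entropy. A time-reversal argument shows that the
costs of the short blocks near time $T$ are summable.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|l|}
\hline
Paper & Distance & Error & Assumptions beyond a Lipschitz drift\\ \hline
Dalalyan \cite{Dal17} & KL & $O(\eta dT)$ & none\\ \hline
Chewi et al.\ \cite{CELSZ} & R\'enyi & $\tilde O(\eta dT)$ & gradient drift\\ \hline
Mou et al.\ \cite{MFWB} & KL & $O(\eta^2d^2T)$ & Lipschitz $\nabla b$, regular initial density\\ \hline
Altschuler--Chewi \cite{AC24} & KL & $\tilde O(\eta^2dT)$ & gradient drift, $|\nabla\Delta U|\lesssim1+|\nabla U|$\\ \hline
Pedrotti--Whalley \cite{PW26} & $\Wass_2^2$ & $O(\eta^2d)$ & strongly convex $U$, stationarity\\ \hline
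Theorem \ref{thm:kl} & KL & $O(\eta^2dT)$ & none\\ \hline
Theorem \ref{thm:renyi} & R\'enyi & $\tilde O(\eta^2dT)$ & none\\ \hline
\end{tabular}
\caption{Error bounds for the Euler--Maruyama scheme when $T\ge1$ and
$|b|^2$ is of order $d$ along the path. Conditions that serve only to
ensure such moment bounds are not listed.}
\label{tab}
\end{table}

\paragraph{Related work:}
For log-smooth targets, Vempala and Wibisono~\cite{VW19} and Chewi et
al.~\cite{CELSZ} analyzed ULA under functional inequalities, with a KL or
R\'enyi bias of order $\eta$. With more smoothness, Li and
Wang~\cite{LW22} proved an $O(\eta^2)$ KL bound that is uniform in time,
and Li, Zha and Tao~\cite{LZT22} proved an $O(\eta\sqrt d)$ Wasserstein
bound in the strongly convex case. In numerical analysis, strong and weak
rates arbitrarily close to $(1+\alpha)/2$ are known for bounded
$\alpha$-H\"older drifts~\cite{BDG21,Hol22}, with constants that are not
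tracked in $d$ and $T$.

Several of our tools come from earlier work. Applying Girsanov's theorem
to a shifted process that hits a prescribed endpoint is due to Arnaudon,
Thalmaier and Wang~\cite{ATW06}, and was developed for discretization
error in~\cite{AC24}. The reduction of the Euler error to a Brownian
quadrature problem appears in~\cite{NS21}; see~\cite{AlCh18} for
quadrature along stationary processes. We use the forward--backward
martingale decomposition of Lyons and Zheng~\cite{LZ88}, and our proof of
Lemma~\ref{lem:quad} follows the pattern of Shaposhnikov's
proof~\cite{Sha16} of Davie's estimate. Conditioning the drift error on
the current position is the main idea of~\cite{MFWB}, and the entropy
approach to time reversal is F\"ollmer's~\cite{Fol85}. Finally, Chen,
Chewi, Lu and Zhang~\cite{CCLZ26} exploit the conditional mean of the
trapezoidal error given the endpoint, for stationary and strongly
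log-concave dynamics. Lemma~\ref{lem:trap} controls a similar quantity
without stationarity.

\paragraph{Notation:}
The Euclidean norm is $|\cdot|$, and $\|V\|=(\E|V|^2)^{1/2}$ for a random
vector $V$. The operator and Frobenius norms of a matrix are
$|\cdot|_{\mathrm{op}}$ and $|\cdot|_{\mathrm F}$. We write
$\fl t=\eta\lfloor t/\eta\rfloor$, and $H_af(x)=\E f(x+\sqrt a\,\xi)$ for
the heat semigroup, where $\xi$ is a standard Gaussian vector. For $q>1$,
the R\'enyi divergence is
$\Ren qPQ=\frac1{q-1}\log\E_P(dP/dQ)^{q-1}$. The letters $c,C$ denote
universal positive constants. In the proofs, $\lesssim$ and $O(\cdot)$
hide only universal constants.

\section{Main Results}

We first state the two theorems and their consequences, and then describe
how the proof is organized.

\subsection{Statement of main results}

We need a single condition on the drift.

\begin{assumption}[Lipschitz drift]\label{ass}
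For some $L>0$, we have $|b(x)-b(y)|\le L|x-y|$ for all $x,y\in\R^d$.
\end{assumption}

Both processes start from the same law $\pi_0$, which is arbitrary. We
extend the scheme~\eqref{eq:euler} to all times by
\begin{align}\label{eq:interp}
  d\hX_t=b(\hX_{\fl t})\,dt+dB_t ,
\end{align}
and measure the size of the drift by the energies
\[
  \hEn=\int_0^T|b(\hX_{\fl t})|^2\,dt,\qquad \En=\int_0^T|b(X_t)|^2\,dt .
\]

\begin{theorem}\label{thm:kl}
Under Assumption~\ref{ass}, for every $\eta\in(0,\frac1{2L}]$ and $T>0$,
\begin{align}\label{eq:main}
  \KL{\hpi_T}{\pi_T}\le C\eta^2L^2\big(d+dLT+\E\hEn\big).
\end{align}
\end{theorem}

The bound is sharp in the following sense.

\begin{proposition}\label{prop:lower}
Let $d$ be even, let $\eta\le\frac1{2L}$, and let $T$ be a positive
multiple of $\eta$ with $\eta L^2T\le1$. There is a linear $L$-Lipschitz
drift for which, with $X_0=\hX_0=0$,
\[
  \KL{\hpi_T}{\pi_T}\ge c\,\eta^2L^2\big(d+dLT+\E\hEn\big).
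\]
\end{proposition}

The energy is easy to bound in the settings of Theorems~1 and~2
of~\cite{MFWB}.

\begin{corollary}\label{cor:moments}
Let Assumption~\ref{ass} hold and let $\eta\le\frac1{2L}$.
\begin{enumerate}
\item[(a)] If $\langle b(x),x\rangle\le-\mu|x|^2+\beta$ for some
$\mu,\beta>0$ and all $x$, and if $\eta\le\mu/(2L^2)$, then
\[
  \KL{\hpi_T}{\pi_T}\le C\eta^2L^2\Big(d+T|b(0)|^2
  +TL^2\Big(\E|X_0|^2+\frac{\beta+d}{\mu}\Big)\Big).
\]
\item[(b)] If $b=-\nabla f$ with $f\ge0$, then
$\KL{\hpi_T}{\pi_T}\le C\eta^2L^2\big(d+dLT+\E f(X_0)\big)$.
\end{enumerate}
\end{corollary}

In terms of $(\eta,d,T)$ with $T\ge1$, both bounds are $O(\eta^2dT)$. The
corresponding bounds in~\cite{MFWB} are $O(\eta^2d^2T)$ and
$O(\eta^2dT(d+T))$, and they also require a Lipschitz Jacobian and a
regular initial density. The condition $\eta\lesssim\mu/L^2$ in part~(a) is
not stated there, but it cannot be dropped. For a planar linear drift
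given by multiplication by a complex number of real part $-\mu$ and
modulus $L$, the scheme diverges exponentially when $\eta>2\mu/L^2$.

For R\'enyi divergences, an exponential moment of the energy replaces its
mean.

\begin{theorem}\label{thm:renyi}
Under Assumption~\ref{ass}, let $q>1$ and $\theta\in(0,1]$, and suppose
that $q\eta L\le c\sqrt\theta$. Then for every $T>0$,
\[
  \Ren q{\hpi_T}{\pi_T}\le Cq\eta^2L^2\Big(d\log\frac1{\eta L}+dLT
  +\frac1\theta\log\E e^{\theta\hEn}\Big).
\]
The same bound holds for $\Ren q{\pi_T}{\hpi_T}$, with $\En$ in place of
$\hEn$.
\end{theorem}

We apply this to sampling from $\gamma\propto e^{-U}$. Recall that
$\gamma$ satisfies a log-Sobolev inequality with constant $\rho$ if
$\mathrm{Ent}_\gamma(g^2)\le\frac2\rho\int|\nabla g|^2d\gamma$ for all
smooth $g$, and a Poincar\'e inequality if
$\mathrm{Var}_\gamma(g)\le\frac1\rho\int|\nabla g|^2d\gamma$. Let
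$N(\varepsilon,\mathrm{dist})$ be the least $k$ such that
$\mathrm{dist}(\hpi_{k\eta},\gamma)\le\varepsilon$.

\begin{corollary}\label{cor:mix}
Suppose that $b=-\frac12\nabla U$ satisfies Assumption~\ref{ass}, and let
$\pi_0=\mathcal N(x_0,\frac1{4L}I)$ with $U(x_0)-\inf U\le d$. Fix $q\ge2$
and $\varepsilon\in(0,1)$, and put $\kappa=\max\{1,2L/\rho\}$. With the
step sizes given in Appendix~\ref{app:mix}, the following hold.
\begin{enumerate}
\item[(a)] Under a log-Sobolev inequality with constant $\rho$,
\[
  N(\varepsilon,\mathrm{dist})=
  \begin{cases}
    \tilde O(\kappa^{3/2}d^{1/2}\varepsilon^{-1/2})
      &\text{for }D_q\text{ and }D_{\mathrm{KL}},\\
    \tilde O(\kappa^{3/2}d^{1/2}\varepsilon^{-1})
      &\text{for }\mathrm{TV}\text{ and }\sqrt\rho\,\Wass_2 .
  \end{cases}
\]
\item[(b)] Under a Poincar\'e inequality with constant $\rho$,
$N(\varepsilon,D_q)=\tilde O(\kappa^{3/2}d^2\varepsilon^{-1/2})$.
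\end{enumerate}
Here $\tilde O$ hides powers of $q$ and of $\log(2\kappa d/\varepsilon)$.
\end{corollary}

Under the same smoothness, the best earlier KL and R\'enyi bounds for ULA
that we know of are $\tilde O(\kappa^2d/\varepsilon)$ in case~(a) and
$\tilde O(\kappa^2d^3/\varepsilon)$ in case~(b)~\cite{VW19,CELSZ}. The KL
rate $\sqrt{d/\varepsilon}$ was obtained in~\cite{AC24} by assuming
third-order smoothness of $U$, or by changing to a randomized midpoint
scheme. For strongly convex $U$ and the distance $\Wass_2$, the bound
of~\cite{PW26} has a better dependence on $\kappa$ than ours. These
comparisons concern ULA; more elaborate samplers can be
faster~\cite{CCLZ26}.

\subsection{Overview of proof}\label{sec:overview}

The proof has three steps, carried out in
Sections~\ref{sec:shift},~\ref{sec:quad} and~\ref{sec:fine}.
Theorem~\ref{thm:renyi} needs only the first two.
Proposition~\ref{prop:lower} and the corollaries are proved in the
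appendices. From now on, Assumption~\ref{ass} holds and $\eta L\le\frac12$.

\paragraph{Step 1:}
We divide $[0,T)$ into blocks $I_j=[t_{j+1},t_j)$ of lengths $\ell_j$,
numbered backward from $T$. Put $t_0=T$ and
$t_1=\max\{\fl T-2\eta,0\}$. For $j\ge1$, as long as $t_j>0$, put
\[
  \ell_j=\min\big\{2^j\eta,\ \eta\lfloor1/(\eta L)\rfloor,\ t_j\big\},
  \qquad t_{j+1}=t_j-\ell_j .
\]
Let $m$ be the index with $t_{m+1}=0$. All $t_j$ with $j\ge1$ are grid
points. Since $\eta\lfloor1/(\eta L)\rfloor\ge\frac1{2L}$, we have
\begin{align}\label{eq:blocks}
  \ell_0<3\eta,\qquad
  \ell_j\le\min\{2\ell_{j-1},1/L\}\ \text{ for }j\ge1,\qquad
  m+1\lesssim\log\frac1{\eta L}+LT .
\end{align}
For a continuous path $\omega$, define the drift error and its integrals
\[
  e_t=b(\omega_t)-b(\omega_{\fl t}),\qquad
  A_{j,t}=\int_{t_{j+1}}^te_s\,ds,\qquad A_j=A_{j,t_j}.
\]
The normalized cost of block $j\ge1$ and that of block $0$ are
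\begin{align}\label{eq:S}
  S_j=\frac1{48\eta^2L^2\ell_j}\Big(|A_j|^2
  +\frac1{\ell_j}\int_{I_j}\big(|A_{j,t}|^2+|A_{j,\fl t}|^2\big)dt\Big),
  \qquad
  S_0=\frac1{12\eta^2L^2}\int_{I_0}|e_t|^2dt .
\end{align}
We write $A_j(\omega)$, $S_j(\omega)$ and so on when the path must be
specified. Lemma~\ref{lem:shift} constructs a process $Y$ with
$Y_T=\hX_T$ that solves~\eqref{eq:sde} up to an extra drift $u$, where
$\int_0^T|u_t|^2dt\lesssim\eta^2L^2\sum_jS_j(\hX)$.

\paragraph{Step 2:}
Next we show that each block costs $O(d)$, and that the drift adds only
its total energy.

\begin{proposition}\label{prop:S}
For any weights $w_0,\ldots,w_m\in[0,1]$ and any $\lambda\in(0,\frac14]$,
the sum $S=\sum_jw_jS_j(\hX)$ satisfies
\begin{align}
  \E S&\le\frac d2\sum_jw_j+\frac12\E\hEn,\label{eq:Smean}\\
  \log\E e^{\lambda S}&\le\frac{\lambda d}2\sum_jw_j
  +\frac12\log\E e^{2\lambda\hEn}.\label{eq:Sexp}
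\end{align}
The same bounds hold with $(X,\En)$ in place of $(\hX,\hEn)$.
\end{proposition}

\paragraph{Step 3:}
Summing over all blocks loses a factor $\log\frac1{\eta L}$, which comes
from the short blocks near $T$. Put
\[
  \tau=\min\{T,1/L\},\qquad J=\{j\ge1:\ 2^j\eta\le\tau/16\}.
\]
By induction on $j$,
\begin{align}\label{eq:dyadic}
  \ell_j=2^j\eta,\qquad t_j=\fl T-\ell_j,\qquad t_{j+1}=\fl T-2\ell_j
  \qquad\text{for }j\in J .
\end{align}
Every block with $j\notin J\cup\{0,m\}$ has length at least $\tau/16$, so
only $O(1+LT)$ blocks lie outside $J$. For the blocks in $J$, we use the
fact that the law of $Y_T$ depends on $u_t$ only through
$\E[u_t\mid Y_t]$. After conditioning, all these blocks together cost no
more than a single one.

\begin{proposition}\label{prop:fine}
Let $dY_t=\alpha_t\,dt+dB_t$ on $[0,T]$, where $Y_0$ is deterministic,
$\alpha$ is adapted, and $\sup_t\|\alpha_t\|^2\le\Lambda/\tau$ for some
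$\Lambda\ge d$. Let $\G_t=\sigma(Y_s:t\le s\le T)$. Then
\[
  \sum_{j\in J}\frac1{\ell_j}\big\|\E[A_j(Y)\mid\G_{t_j}]\big\|^2
  \lesssim\eta^2L^2\Lambda .
\]
\end{proposition}

\section{Shifted Interpolation and Divergence Bounds}\label{sec:shift}

In this section we construct the shifted process, and deduce both theorems
from Propositions~\ref{prop:S} and~\ref{prop:fine}. Set $A_{m+1}=0$. For a
path $\omega$, define
\[
  v_t=\frac{A_{j+1}}{\ell_j}+\one_{\{j=0\}}\,e_t\quad\text{for }t\in I_j,
  \qquad Z_t=\int_0^t(e_s-v_s)\,ds .
\]
Both $v_t$ and $Z_t$ depend only on the path up to time $t$. Thus $Z$
stores the error made during one block, and $v$ removes it at a constant
rate during the next. The error of the final block is removed as it
arises.

\begin{lemma}\label{lem:shift}
For every path, we have $Z_0=Z_T=0$ and
\begin{align}
  \int_0^T|v_t|^2dt&\lesssim\eta^2L^2\sum_{j=0}^mS_j,\label{eq:v}\\
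  L^2\int_0^T\big(|Z_t|^2+|Z_{\fl t}|^2\big)dt
  &\lesssim\eta^2L^2\sum_{j=1}^mL\ell_jS_j .\label{eq:Z}
\end{align}
Moreover, the processes $Y=\hX+Z(\hX)$ and $Y'=X-Z(X)$ satisfy
\begin{align}
  dY_t&=\big(b(Y_t)+u_t\big)dt+dB_t,
  &u_t&=b(\hX_t)-b(Y_t)-v_t(\hX),\label{eq:Y}\\
  dY'_t&=\big(b(Y'_{\fl t})+u'_t\big)dt+dB_t,
  &u'_t&=b(X_{\fl t})-b(Y'_{\fl t})+v_t(X).\label{eq:Yprime}
\end{align}
\end{lemma}

\begin{proof}
Induction over the blocks, starting from $I_m$, gives
\[
  Z_t=\one_{\{j\ge1\}}A_{j,t}+\frac{t_j-t}{\ell_j}A_{j+1}
  \qquad\text{for }t\in[t_{j+1},t_j].
\]
In particular $Z_T=0$. Since $\ell_j\le2\ell_{j-1}$, the left side
of~\eqref{eq:v} is at most
$2\int_{I_0}|e_t|^2dt+4\sum_{j\ge1}|A_j|^2/\ell_j$, which
proves~\eqref{eq:v}. Since $t\in I_j$ implies $\fl t\in I_j$, the integral
in~\eqref{eq:Z} is at most
\[
  \sum_{j\ge1}\Big(2\int_{I_j}\big(|A_{j,t}|^2+|A_{j,\fl t}|^2\big)dt
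  +4\ell_{j-1}|A_j|^2\Big)
  \lesssim\eta^2L^2\sum_{j\ge1}(\ell_j+\ell_{j-1})\ell_jS_j .
\]
All block lengths are $O(1/L)$, so~\eqref{eq:Z} follows. Finally, the
drift of $Y$ is $b(\hX_{\fl t})+e_t-v_t=b(\hX_t)-v_t$, and that of $Y'$ is
$b(X_t)-e_t+v_t=b(X_{\fl t})+v_t$.
\end{proof}

Given the initial point, each of $b(\hX_{\fl t})$, $b(X_t)$, $u_t$ and
$u'_t$ is an adapted functional of $B$. By Gr\"onwall's inequality, it
grows at most linearly in $\sup_{s\le t}|B_s|$. Bene\v s' criterion
\cite[Corollary~3.5.16]{KS} then shows that the corresponding stochastic
exponentials are martingales, so Girsanov's theorem applies to these
drifts.

\subsection{Proof of Theorem~\ref{thm:renyi}}

Let $P$ be the underlying probability measure, and define $Q$ by
\[
  \frac{dQ}{dP}=\exp\Big(-\int_0^T\langle u_t,dB_t\rangle
  -\frac12\int_0^T|u_t|^2dt\Big).
\]
Under $Q$, the process $Y$ solves~\eqref{eq:sde} with initial law $\pi_0$,
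so $Y_T\sim\pi_T$. Under $P$, we have $Y_T=\hX_T\sim\hpi_T$. Write
$p=q-1$. By data processing and the Cauchy--Schwarz inequality,
\[
  e^{p\Ren q{\hpi_T}{\pi_T}}
  \le\E e^{p\int\langle u,dB\rangle+\frac p2\int|u|^2}
  \le\Big(\E e^{2p\int\langle u,dB\rangle-2p^2\int|u|^2}\Big)^{1/2}
     \Big(\E e^{(2p^2+p)\int|u|^2}\Big)^{1/2}.
\]
The first factor is at most $1$. Since $|u_t|\le|v_t|+L|Z_t|$,
Lemma~\ref{lem:shift} gives $\int|u|^2\le C_0\eta^2L^2S$, where
$S=\sum_jS_j(\hX)$ and $C_0$ is universal. Put $\lambda=2pqC_0\eta^2L^2$.
If $c$ is small enough, then $\lambda\le\theta/4$. By~\eqref{eq:Sexp} and
Jensen's inequality,
\[
  \Ren q{\hpi_T}{\pi_T}\le\frac1{2p}\log\E e^{\lambda S}
  \le qC_0\eta^2L^2\Big(\frac{d(m+1)}2
  +\frac1\theta\log\E e^{\theta\hEn}\Big).
\]
The first claim now follows from~\eqref{eq:blocks}. For the second, repeat
the argument with $(Y',u')$, using $|u'_t|\le|v_t|+L|Z_{\fl t}|$. Under $P$
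we have $Y'_T=X_T$, and under $Q$ the process $Y'$
solves~\eqref{eq:interp}. \qed

\subsection{Proof of Theorem~\ref{thm:kl}}

We use two known facts.
\begin{enumerate}
\item[(F1)] Let $dV_t=(g(V_t)+a_t)dt+dB_t$, with $g$ Lipschitz and $a$
adapted. The KL divergence of the path law of $V$ from that of the
solution with $a=0$ and the same initial law is at most
$\frac12\E\int|a_t|^2dt$. For $g=0$ see~\cite[Proposition~1]{Leh13}. The
general case follows by data processing, since $V$ is a fixed function of
$V_0$ and $B+\int a$.
\item[(F2)] Let $dV_t=a_t\,dt+dB_t$, with $a$ adapted and
$\E\int|a_t|dt<\infty$, and put $\tilde a(t,y)=\E[a_t\mid V_t=y]$. Then
$d\tilde V_t=\tilde a(t,\tilde V_t)dt+d\tilde B_t$ has a weak solution with
the same one-time marginals as $V$ \cite[Corollary~3.7]{BS13}.
\end{enumerate}

The KL divergence is jointly convex and the right side of~\eqref{eq:main}
is affine in $\pi_0$. We may therefore assume that the initial point is
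deterministic, so that all moments below are finite. Let $Y$, $u$, $v$ and
$Z$ be built from $\hX$ as in Lemma~\ref{lem:shift}. Applying (F2) to $Y$,
and then (F1) to the resulting process, gives
\begin{align}\label{eq:marginal}
  \KL{\hpi_T}{\pi_T}\le\frac12\int_0^T\big\|\E[u_t\mid Y_t]\big\|^2dt
  \le L^2\int_0^T\|Z_t\|^2dt+\int_0^T\big\|\E[v_t\mid Y_t]\big\|^2dt .
\end{align}
By~\eqref{eq:Z} and~\eqref{eq:Smean}, with $w_0=0$ and $w_j=L\ell_j$ for
$j\ge1$,
\begin{align}\label{eq:Zmean}
  L^2\int_0^T\big(\|Z_t\|^2+\|Z_{\fl t}\|^2\big)dt
  \lesssim\eta^2L^2\big(dLT+\E\hEn\big).
\end{align}
For $t\in I_{j-1}$, the vector $Y_t$ is $\G_{t_j}$-measurable. Hence the
last term of~\eqref{eq:marginal} is at most
\begin{align}\label{eq:split}
  C\eta^2L^2\sum_{j\notin J}\E S_j(\hX)
  +4\sum_{j\in J}\frac1{\ell_j}\big\|\E[A_j(\hX)\mid\G_{t_j}]\big\|^2 .
\end{align}
The first sum has $O(1+LT)$ terms, so by~\eqref{eq:Smean} it is
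$O(d+dLT+\E\hEn)$. For the second sum we may assume that $J$ is nonempty,
so that $\eta\le\tau$. Assumption~\ref{ass} gives
\[
  \frac1{\ell_j}|A_j(\hX)-A_j(Y)|^2
  \le2L^2\int_{I_j}\big(|Z_t|^2+|Z_{\fl t}|^2\big)dt .
\]
By~\eqref{eq:Zmean}, we may thus replace $A_j(\hX)$ with $A_j(Y)$
in~\eqref{eq:split}. It remains to verify the hypothesis of
Proposition~\ref{prop:fine} with $\Lambda$ a constant multiple of
$\Lambda_0=d+\E\hEn$.

Equation~\eqref{eq:interp} gives
$\|\hX_t-\hX_s\|^2\le2|t-s|\Lambda_0$ on $[0,T]$. Any $t\in[0,T]$ lies in a
subinterval of length $\tau$, and this subinterval contains a time $s$ with
$\|b(\hX_{\fl s})\|^2\le\Lambda_0/\tau$. Since $|t-\fl s|\le2\tau$ and
$L\tau\le1$,
\[
  \|b(\hX_t)\|\le\sqrt{\Lambda_0/\tau}+2L\sqrt{\tau\Lambda_0}
  \le3\sqrt{\Lambda_0/\tau}.
\]
It follows that $\|v_t\|\le3\sup_s\|e_s\|\le18\sqrt{\Lambda_0/\tau}$. So
the drift $\alpha_t=b(\hX_t)-v_t$ of $Y$ satisfies
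$\|\alpha_t\|\le21\sqrt{\Lambda_0/\tau}$, as required. \qed

\section{Controlling the Block Errors: Proof of
Proposition~\ref{prop:S}}\label{sec:quad}

Along a Brownian path, $|e_t|$ can be of order $L\sqrt{\eta d}$. The next
lemma shows that its integral over a time $t$ is only of order
$\eta L\sqrt{td}$, as if the errors of different steps were independent
and centered.

\begin{lemma}\label{lem:quad}
Let $W$ be a Brownian motion started at any $x\in\R^d$. For all $t>0$,
\[
  \E\exp\bigg(\frac1{16\eta^2L^2t}
  \Big|\int_0^t\big(b(W_s)-b(W_{\fl s})\big)ds\Big|^2\bigg)\le2^{d/2}.
\]
\end{lemma}

We prove the lemma in Section~\ref{sec:quadproof}, after deducing the
proposition. Let $W$ be a Brownian motion with initial law $\pi_0$. For
$j\ge1$, the cost $S_j(W)$ is an average of quantities
$|A_{j,t}|^2/(16\eta^2L^2\ell_j)$ with $t-t_{j+1}\le\ell_j$. The cost
$S_0(W)$ is at most the average of $|W_t-W_{\fl t}|^2/(4\eta)$ over $I_0$,
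and $\E e^{|\xi|^2/4}=2^{d/2}$. So Lemma~\ref{lem:quad}, the Markov
property at the grid point $t_{j+1}$, and Jensen's inequality give
\[
  \E\big[e^{w_jS_j(W)}\mid W_s,\ s\le t_{j+1}\big]\le2^{w_jd/2}
  \qquad\text{for }0\le j\le m .
\]
Iterating, we find that $\log\E\exp\sum_jw_jS_j(W)\le\frac d2\sum_jw_j$.

Now let $G=\int_0^T\langle b(\hX_{\fl t}),dB_t\rangle+\frac12\hEn$. Under
the measure $e^{-G}dP$, the process $\hX$ is a Brownian motion with initial
law $\pi_0$. Therefore
\[
  \log\E e^{S-G}\le\frac d2\sum_jw_j .
\]
If $\E\hEn<\infty$, then $\E G=\frac12\E\hEn$, and Jensen's inequality
gives~\eqref{eq:Smean}. For~\eqref{eq:Sexp}, write
$S=(S-G)+(G-\hEn)+\hEn$ and apply H\"older's inequality:
\[
  \E e^{\lambda S}\le\big(\E e^{S-G}\big)^\lambda
  \big(\E e^{G-\hEn}\big)^\lambda
  \big(\E e^{\lambda\hEn/(1-2\lambda)}\big)^{1-2\lambda}.
\]
The second factor is at most $1$, because $e^{G-\hEn}$ is a stochastic
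exponential. The third is at most $(\E e^{2\lambda\hEn})^{1/2}$, because
$1-2\lambda\ge\frac12$. The proof for $X$ is identical, with $b(X_t)$ in
place of $b(\hX_{\fl t})$. \qed

\subsection{Proof of Lemma~\ref{lem:quad}}\label{sec:quadproof}

By mollification and Fatou's lemma, we may assume that $b$ is smooth, with
$|\nabla b|_{\mathrm{op}}\le L$. The reversed process $\bar W_r=W_{t-r}$ is
a Brownian bridge to $x$. In its own filtration, it satisfies
\[
  d\bar W_r=-\frac{\bar W_r-x}{t-r}\,dr+d\bar B_r
\]
for a Brownian motion $\bar B$, and the drift is almost surely integrable
on $[0,t]$. Apply It\^o's formula to $b(W)$ on $[\fl s,s]$ and to
$b(\bar W)$ on $[t-s,t-\fl s]$, and subtract. The terms containing
$\Delta b$ cancel, leaving
\[
  2\big(b(W_s)-b(W_{\fl s})\big)=\int_{\fl s}^s\nabla b(W_r)\,dW_r
  -\int_{t-s}^{t-\fl s}\nabla b(\bar W_r)\,d\bar B_r
  +\int_{\fl s}^s\nabla b(W_r)\frac{W_r-x}r\,dr .
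\]
Integrate over $s\in[0,t]$, and put
$k_r=\min\{\fl r+\eta,t\}-r\in[0,\eta]$. By the stochastic Fubini theorem,
the integral $A$ in the lemma satisfies $2A=M-\bar M+\Gamma$, where
\[
  M=\int_0^tk_r\nabla b(W_r)\,dW_r,\quad
  \bar M=\int_0^tk_{t-r}\nabla b(\bar W_r)\,d\bar B_r,\quad
  \Gamma=\int_0^tk_r\nabla b(W_r)\frac{W_r-x}r\,dr .
\]

Put $\sigma=\eta L\sqrt t$ and $\psi(z)=e^{z^2/4}$. The integrand of $M$
has operator norm at most $\eta L$, so
$\E e^{\langle y,M\rangle}\le e^{\sigma^2|y|^2/2}$ for every $y\in\R^d$.
Averaging over $y=\xi/(\sqrt2\sigma)$ gives
$\E\psi(|M|/\sigma)\le\E\psi(|\xi|)=2^{d/2}$. The same holds for $\bar M$.
Next,
\[
  \frac{|\Gamma|}{2\sigma}\le\int_0^t\frac{|W_r-x|}{\sqrt r}\,
  \frac{dr}{2\sqrt{rt}} ,
\]
and $dr/(2\sqrt{rt})$ is a probability measure on $[0,t]$. Jensen's
inequality gives $\E\psi(|\Gamma|/(2\sigma))\le2^{d/2}$. Finally,
\[
  \frac{|A|}{2\sigma}\le\frac14\cdot\frac{|M|}\sigma
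  +\frac14\cdot\frac{|\bar M|}\sigma+\frac12\cdot\frac{|\Gamma|}{2\sigma},
\]
and the lemma follows from the convexity of $\psi$. \qed

\section{Time Reversal and the Short Blocks: Proof of
Proposition~\ref{prop:fine}}\label{sec:fine}

Throughout this section, $Y$ is as in Proposition~\ref{prop:fine}. The
first lemma says that near time $T$, the process is close to a Brownian
motion when it is run backward.

\begin{lemma}\label{lem:reverse}
There is a process $\bar\alpha$, with $\bar\alpha_t$ measurable with respect
to $\G_t$, such that
\[
  \bar B_r=Y_{T-r}-Y_T-\int_{T-r}^T\bar\alpha_t\,dt,\qquad 0\le r\le\tau/4,
\]
is a Brownian motion in the filtration $(\G_{T-r})_r$. Moreover,
$\E\int_{T-r}^T|\bar\alpha_t|^2dt\lesssim\Lambda(r/\tau)^{1/3}$ for all
$r\le\tau/4$.
\end{lemma}

For $j\in J$, equation~\eqref{eq:dyadic} gives
$T-t_{j+1}\le3\ell_j\le\tau/4$. Hence
\begin{align}\label{eq:delta}
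  \delta_j:=\E\int_{t_{j+1}}^T\big(|\alpha_t|^2+|\bar\alpha_t|^2\big)dt
  \lesssim\Lambda(\ell_j/\tau)^{1/3}.
\end{align}
We split the block error into a boundary term and the errors of the
trapezoidal rule:
\begin{align}\label{eq:decomp}
  A_j(Y)=-\frac\eta2V_j+\sum_{s\in I_j\cap\eta\mathbb Z}R_s,
\end{align}
where
\[
  V_j=b(Y_{t_{j+1}})-b(Y_{t_j}),\qquad
  R_s=\int_s^{s+\eta}b(Y_t)\,dt-\frac\eta2\big(b(Y_s)+b(Y_{s+\eta})\big).
\]

\begin{lemma}\label{lem:boundary}
We have
$\sum_{j\in J}\ell_j^{-1}\|\E[V_j\mid\G_{t_j}]\|^2\lesssim L^2\Lambda$.
\end{lemma}

\begin{lemma}\label{lem:trap}
For every $j\in J$ and every integer $K\ge2$,
\[
  \frac1{\ell_j}\bigg\|\E\Big[\sum_{s\in I_j\cap\eta\mathbb Z}R_s
  \Bigm|\G_{t_j}\Big]\bigg\|^2
  \lesssim\eta^2L^2\Big(\frac d{K^2}+K^2\delta_j+K^22^{-j}\Lambda\Big).
\]
\end{lemma}

To finish, take $K=1+\lceil\min\{2^j,\tau/\ell_j\}^{1/12}\rceil$ in
Lemma~\ref{lem:trap}. By~\eqref{eq:delta}, the right side is then
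\[
  O\Big(\eta^2L^2\Lambda\big(2^{-j/6}+(\ell_j/\tau)^{1/6}\big)\Big).
\]
Both series are geometric, so the sum over $j\in J$ is
$O(\eta^2L^2\Lambda)$. Together with~\eqref{eq:decomp} and
Lemma~\ref{lem:boundary}, this proves Proposition~\ref{prop:fine}. \qed

\subsection{Proof of Lemma~\ref{lem:reverse}}

We use the following theorem of F\"ollmer~\cite{Fol85}; see
also~\cite{Leo12}. Suppose that the law of a continuous process has finite
KL divergence $h$ from the Wiener measure with the same initial law. Then,
in its own filtration, the process is a Brownian motion plus the integral
of an adapted drift, and the expected squared integral of that drift is
$2h$.

Let $h(r)$ be this divergence for the process $(Y_{T-s})_{0\le s\le r}$.
Since the semimartingale decomposition is unique, the drifts obtained for
different $r$ agree. It thus suffices to prove that
$h(r)\lesssim\Lambda(r/\tau)^{1/3}$ for $0<r\le\tau/4$.

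Put $\sigma=r^{2/3}\tau^{1/3}$, so that $r\le\sigma$ and $r+\sigma\le\tau$,
and let $t_*=T-r-\sigma$. Consider three laws for a triple $(x,y,\zeta)$.
\begin{itemize}
\item $P$ is the law of $\big(Y_{t_*},\,Y_T,\,(Y_{T-s}-Y_T)_{s\le r}\big)$.
\item $Q$ is the law of the same triple when $Y$ is continued after time
$t_*$ as a Brownian motion.
\item Under $Q'$, the point $x$ has the law of $Y_{t_*}$, the law of $y$
given $x$ is $\mathcal N(x,\sigma I)$, and $\zeta$ is a Brownian motion
independent of $(x,y)$.
\end{itemize}
The number $h(r)$ is the expected divergence of the $P$-law of $\zeta$
given $y$ from the Wiener measure. By data processing and the chain rule,
$h(r)\le\KL P{Q'}$. Under $Q$, the path $\zeta$ is a Brownian motion
independent of $x$, and the law of $y$ given $(x,\zeta)$ is
$\mathcal N(x-\zeta_r,\sigma I)$. Hence
$\log(dQ/dQ')=(|y-x|^2-|y+\zeta_r-x|^2)/(2\sigma)$, and
\[
  \KL P{Q'}=\KL PQ
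  +\frac{\|Y_T-Y_{t_*}\|^2-\|Y_{T-r}-Y_{t_*}\|^2}{2\sigma}.
\]
By (F1), we have $\KL PQ\le\sigma\Lambda/\tau$. An increment of $Y$ over a
time $a\le\tau$ differs from that of $B$ by at most $a\sqrt{\Lambda/\tau}$
in the norm $\|\cdot\|$, so its squared norm is
$ad+O(\Lambda a^{3/2}\tau^{-1/2})$. Taking $a=\sigma+r$ and $a=\sigma$, we
conclude that
\[
  h(r)\lesssim\frac{\sigma\Lambda}\tau+\frac{rd}\sigma
  +\Lambda\sqrt{\frac\sigma\tau}\lesssim\Lambda(r/\tau)^{1/3}.
\]
This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:boundary}}

The sum telescopes up to small errors. Define
$F_j=b(Y_{\fl T})-b(Y_{t_j})$, so that $F_{j+1}=F_j-V_j$. For $j\in J$,
equation~\eqref{eq:dyadic} shows that $F_j$ and $V_j$ are the forward and
backward increments of $b(Y)$ from time $t_j$, over the same duration
$\ell_j$. Write $y=Y_{t_j}$, and define their Brownian counterparts
\[
  F'=b(y+B_{\fl T}-B_{t_j})-b(y),\qquad
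  V'=b(y+\bar B_{T-t_{j+1}}-\bar B_{T-t_j})-b(y).
\]
By Assumption~\ref{ass} and the Cauchy--Schwarz inequality,
\begin{align}\label{eq:close}
  \|F_j-F'\|\le L\sqrt{\ell_j\delta_j},\qquad
  \|V_j-V'\|\le L\sqrt{\ell_j\delta_j}.
\end{align}
The increment of $B$ is independent of $y$, and that of $\bar B$ is
independent of $\G_{t_j}$. With $g_j=H_{\ell_j}b(y)-b(y)$, we therefore
have
\[
  \|F'\|=\|V'\|\le L\sqrt{\ell_jd},\qquad
  \E[F'\mid y]=\E[V'\mid\G_{t_j}]=g_j .
\]
Since $F_j$ is $\G_{t_j}$-measurable,
\[
  \E\langle F_j,V'\rangle=\E\langle F_j,g_j\rangle
  =\|g_j\|^2+\E\langle F_j-F',g_j\rangle .
\]
All five vectors $F_j,V_j,F',V',g_j$ have norm $O(L\sqrt{\ell_j\Lambda})$.
By~\eqref{eq:close}, it follows that $\|V_j\|^2=\|F_j\|^2$ and
$\E\langle F_j,V_j\rangle=\|g_j\|^2$, each up to an error
$O(L^2\ell_j\sqrt{\Lambda\delta_j})$. Expanding
$\|F_{j+1}\|^2=\|F_j-V_j\|^2$, dividing by $2\ell_j$ and
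using~\eqref{eq:delta}, we obtain
\[
  \frac{\|g_j\|^2}{\ell_j}
  =\frac{\|F_j\|^2}{2^j\eta}-\frac{\|F_{j+1}\|^2}{2^{j+1}\eta}
  +O\big(L^2\Lambda(\ell_j/\tau)^{1/6}\big).
\]
The set $J$ consists of consecutive integers starting at $1$, and
$\|F_1\|^2\lesssim L^2\eta\Lambda$. Summing gives
$\sum_{j\in J}\|g_j\|^2/\ell_j\lesssim L^2\Lambda$. Finally,
$\|\E[V_j\mid\G_{t_j}]\|^2\le2\|g_j\|^2+2L^2\ell_j\delta_j$
by~\eqref{eq:close}, and $\sum_{j\in J}\delta_j\lesssim\Lambda$. \qed

\subsection{Proof of Lemma~\ref{lem:trap}}

We predict each $R_s$ from the position of $Y$ about $K$ steps later. The
prediction is the Laplacian of a function whose Jacobian is small in
Frobenius norm.

Let $\nu$ be the uniform probability measure on $[0,\eta]$ minus the
uniform probability measure on $\{0,\eta\}$. It has total variation $2$,
it integrates affine functions to zero, and
$R_s=\eta\int b(Y_{s+z})\,\nu(dz)$. Call a grid point $s\in I_j$
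\emph{early} if $s+(K+1)\eta\le t_j$. At most $K$ grid points of $I_j$ are
not early. Since $\|Y_{s+z}-Y_s\|\lesssim\sqrt{\eta\Lambda}$ for
$z\le\eta$, we have $\|R_s\|\lesssim\eta L\sqrt{\eta\Lambda}$, and so
\begin{align}\label{eq:late}
  \Big\|\sum_{s\text{ not early}}R_s\Big\|^2
  \lesssim K^2\eta^3L^2\Lambda=\eta^2L^2\ell_j\,K^22^{-j}\Lambda .
\end{align}

\paragraph{Prediction.}
For early $s$ and $t\in[s+K\eta,s+(K+1)\eta)$, define
\[
  \Phi_t=-\int\Big(\int_0^zH_{t-s-w}b\;dw\Big)\nu(dz).
\]
These time intervals are disjoint, and we denote their union by
$I'\subset I_j$. Since $\partial_aH_ab=\frac12\Delta H_ab$ and $\nu$ has
total mass zero,
\begin{align}\label{eq:lap}
  \tfrac12\Delta\Phi_t=\int H_{t-s-z}b\;\nu(dz).
\end{align}
For $t_{j+1}\le t'\le t\le t_j$, Lemma~\ref{lem:reverse} expresses
$Y_{t'}-Y_t$ as $\int_{t'}^t\bar\alpha$ plus a Brownian increment that is
independent of $\G_t\supset\G_{t_j}$. Hence
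\[
  \Big|\E\big[b(Y_{t'})-H_{t-t'}b(Y_t)\bigm|\G_{t_j}\big]\Big|
  \le L\,\E\Big[\int_{t'}^t|\bar\alpha_r|\,dr\Bigm|\G_{t_j}\Big].
\]
Take $t'=s+z$, integrate in $z$ and $t$, and sum over early $s$. Almost
every time $r$ lies in at most $K+1$ of the intervals $[s,s+(K+1)\eta]$.
By~\eqref{eq:lap}, we obtain
\begin{align}\label{eq:predict}
  \bigg\|\E\Big[\sum_{s\text{ early}}R_s
  -\frac12\int_{I'}\Delta\Phi_t(Y_t)\,dt\Bigm|\G_{t_j}\Big]\bigg\|
  \le2(K+1)\eta L\sqrt{\ell_j\delta_j}.
\end{align}

\paragraph{Bounds on the Jacobian.}
We claim that, everywhere on $\R^d$,
\begin{align}\label{eq:jac}
  |\nabla\Phi_t|_{\mathrm{op}}\le2\eta L,\qquad
  |\nabla\Phi_t|_{\mathrm F}\le4\eta L\sqrt d/K .
\end{align}
The first bound holds because every $H_ab$ is $L$-Lipschitz. For the
second, we use $\int z\,\nu(dz)=0$ to write
\[
  \Phi_t=\int\int_0^z\big(H_{t-s}b-H_{t-s-w}b\big)\,dw\;\nu(dz).
\]
Put $a=t-s-w$, so that $a\ge K\eta/2$. The integrand equals $H_{a/2}f$,
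where $f=H_{a/2+w}b-H_{a/2}b$. Using the same Gaussian vector in both
terms of $f$ gives
\[
  \sup|f|\le L\sqrt d\,\big(\sqrt{a/2+w}-\sqrt{a/2}\big)
  \le Lw\sqrt{d/(2a)} .
\]
Moreover,
$\nabla H_{a/2}f(x)=\sqrt{2/a}\;\E[f(x+\sqrt{a/2}\,\xi)\,\xi^\top]$. The
coordinates of $\xi$ are orthonormal in $L^2$, so Bessel's inequality
gives
\[
  |\nabla H_{a/2}f|_{\mathrm F}\le\sqrt{2/a}\,\sup|f|
  \le Lw\sqrt d/a\le2L\sqrt d/K .
\]
This proves~\eqref{eq:jac}.

\paragraph{Forward--backward decomposition.}
On each grid interval in $I'$, the function
$(t,x)\mapsto\nabla\Phi_t(x)$ is bounded and smooth. Write
$\Psi_t=\nabla\Phi_t(Y_t)$. For a partition $(r_i)$ of such an interval,
\[
  \sum_i\Psi_{r_i}(Y_{r_{i+1}}-Y_{r_i})
  +\sum_i\Psi_{r_{i+1}}(Y_{r_i}-Y_{r_{i+1}})
  =-\sum_i(\Psi_{r_{i+1}}-\Psi_{r_i})(Y_{r_{i+1}}-Y_{r_i}).
\]
Let the mesh tend to zero. In probability, the two sums on the left
converge to It\^o integrals against $Y$ and against its time reversal. The
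sum on the right converges to the covariation $\int\Delta\Phi_t(Y_t)dt$.
Thus
\[
  -\int_{I'}\Delta\Phi_t(Y_t)\,dt=\int_{I'}\Psi_t\,dB_t
  +\int_{T-I'}\Psi_{T-r}\,d\bar B_r
  +\int_{I'}\Psi_t(\alpha_t+\bar\alpha_t)\,dt .
\]
We bound the stochastic integrals by the It\^o isometry and the Frobenius
bound in~\eqref{eq:jac}, and the last integral by the operator bound. This
gives
\begin{align}\label{eq:LZ}
  \Big\|\int_{I'}\Delta\Phi_t(Y_t)\,dt\Big\|^2
  \lesssim\eta^2L^2\ell_j\Big(\frac d{K^2}+\delta_j\Big).
\end{align}
The lemma follows from~\eqref{eq:late},~\eqref{eq:predict}
and~\eqref{eq:LZ}. \qed

\section{Discussion}

A Lipschitz drift is enough for the Euler--Maruyama scheme to have KL
error of order $\eta^2$, with linear dependence on the dimension and no
exponential growth in time beyond that of the energy. Since linear drifts
attain the bound, no assumption of higher smoothness can improve it in
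general.

Two questions remain. We do not know whether the logarithm in
Theorem~\ref{thm:renyi} is necessary; the argument of
Section~\ref{sec:fine}, which removes it for the KL divergence, controls
only second moments. Also, our shift relies on the noise being additive
and non-degenerate, so multiplicative noise and underdamped dynamics would
need further ideas.

\appendix

\section{Proof of Proposition~\ref{prop:lower}}

For $s\ge0$, the divergence of $\mathcal N(0,(1+s)\sigma^2I)$ from
$\mathcal N(0,\sigma^2I)$ is $\frac d2(s-\log(1+s))$. It increases with
$s$, and it is at least $ds^2/8$ for $s\le1$. Write $T=n\eta$. In both
cases below, $\pi_T$ and $\hpi_T$ are centered isotropic Gaussians.

If $LT\le1$, take $b(x)=-Lx$. The variances per coordinate of $\pi_T$ and
$\hpi_T$ are
\[
  \frac{1-e^{-2LT}}{2L}\qquad\text{and}\qquad
  \frac{1-(1-\eta L)^{2n}}{L(2-\eta L)} .
\]
Hence $s\ge\eta L/2$, and the divergence is at least $d\eta^2L^2/32$. On
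the other hand, $\E\hEn\le dL^2T^2\le d$.

If $LT>1$, then $n\ge2$. Take $b(x)=L\Omega x$, where $\Omega$ is
orthogonal and antisymmetric. The variances are $T$ and
$\eta\sum_{k<n}(1+\eta^2L^2)^k\ge T(1+\eta L^2T/4)$. So the divergence is at
least $d\eta^2L^4T^2/128$. Since $(1+\eta^2L^2)^n\le e$, we also have
$d+dLT+\E\hEn\le(2+e)dL^2T^2$. \qed

\section{Proof of Corollary~\ref{cor:moments}}

By Theorem~\ref{thm:kl}, it suffices to bound $\E\hEn$.

\paragraph{Part (a):}
Let $m_k=\E|\hX_{k\eta}|^2$. Using $|b(x)|^2\le2|b(0)|^2+2L^2|x|^2$ and
$2\eta L^2\le\mu$, we get
\[
  m_{k+1}\le(1-\eta\mu)m_k+\eta\big(2\beta+d+2\eta|b(0)|^2\big).
\]
The hypotheses force $\mu\le L$, so $\eta\mu\le\frac12$. Hence
$m_k\le m_0+(2\beta+d)/\mu+|b(0)|^2/L^2$ for all $k$, and
\[
  \E\hEn\le4T|b(0)|^2+2TL^2\big(m_0+(2\beta+d)/\mu\big).
\]
The term $dLT$ is at most $TL^2d/\mu$.

\paragraph{Part (b):}
Write $b_k=b(\hX_{k\eta})$. Since $\nabla f$ is $L$-Lipschitz and
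$\eta L\le\frac12$,
\[
  f(\hX_{(k+1)\eta})\le f(\hX_{k\eta})-\frac\eta2|b_k|^2
  -\sqrt\eta\,\langle b_k,\xi_k\rangle+\eta L|\xi_k|^2 .
\]
Let $n=\lceil T/\eta\rceil$, and put $\En'=\eta\sum_{k<n}|b_k|^2\ge\hEn$,
$M=-\sqrt\eta\sum_{k<n}\langle b_k,\xi_k\rangle$ and
$\Xi=\eta L\sum_{k<n}|\xi_k|^2$. Summing over $k$ and using $f\ge0$, as
in~\cite{MFWB}, we get
\begin{align}\label{eq:descent}
  \tfrac12\En'\le f(\hX_0)+M+\Xi .
\end{align}
Taking expectations gives $\E\hEn\le2\E f(X_0)+2dL(T+\eta)$. \qed

\section{Proof of Corollary~\ref{cor:mix}}\label{app:mix}

Decreasing $\rho$ if necessary, we may assume that $\kappa=2L/\rho$. A
Poincar\'e inequality with constant $\rho$ holds in both cases. Put
$f=\frac12(U-\inf U)$, so that $b=-\nabla f$ and $f\ge0$. Since
$|\nabla f(x_0)|^2\le2Lf(x_0)$,
\begin{align}\label{eq:fquad}
  f(x)\le2f(x_0)+L|x-x_0|^2\le d+L|x-x_0|^2 .
\end{align}

\paragraph{Discretization error.}
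By~\eqref{eq:descent},
$\frac1{16}\En'\le\frac14f(\hX_0)+(\frac14M-\frac1{16}\En')+\frac14\Xi$.
Given $\hX_0$, we have $\E e^{M/2-\En'/8}=1$ and
$\E e^{\Xi/2}=(1-\eta L)^{-nd/2}\le e^{dL(T+\eta)}$. The Cauchy--Schwarz
inequality and~\eqref{eq:fquad} give
\[
  \log\E e^{\hEn/16}\le\tfrac12dL(T+\eta)+\log\E e^{f(X_0)/4}
  \lesssim d+dLT .
\]
When $q\eta L$ is below a universal constant, Theorem~\ref{thm:renyi} with
$\theta=\frac1{16}$ therefore yields
\begin{align}\label{eq:disc}
  \Ren{2q}{\hpi_T}{\pi_T}\lesssim q\eta^2L^2d\Big(LT+\log\frac1{\eta L}\Big).
\end{align}

\paragraph{Convergence of the diffusion.}
The covariance of $\gamma$ is at most $I/\rho$, so its differential entropy
is at most $\frac d2\log(2\pi e/\rho)$. Hence
$\sup\gamma\ge(\rho/(2\pi e))^{d/2}$. Since $\gamma=e^{-2f}\sup\gamma$,
the bound~\eqref{eq:fquad} gives
\[
  \sup\log\frac{\pi_0}\gamma\le R:=2d+\frac d2\log(2e\kappa).
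\]
Vempala and Wibisono~\cite{VW19} prove the following for
$\phi(t)=\Ren p{\pi_t}\gamma$ with $p\ge2$, stated here in our time scale:
$\phi'\le-\frac\rho p\phi$ under a log-Sobolev inequality, and
$\phi'\le-\frac\rho p\min\{1,\phi\}$ under a Poincar\'e inequality. Thus
$\Ren{2q-1}{\pi_T}\gamma\le\varepsilon/2$ for all $T\ge T_*$, where
\[
  T_*=\frac{2q}\rho\log\frac{2R}\varepsilon\quad\text{in case (a)},\qquad
  T_*=\frac{2q}\rho\Big(R+\log\frac2\varepsilon\Big)\quad\text{in case (b)}.
\]
In both cases $LT_*\ge1$.

\paragraph{Conclusion.}
For a small universal constant $c'$, choose
\[
  \eta=\frac{c'}{qL}
  \bigg(\frac\varepsilon{dLT_*\log(2dLT_*/\varepsilon)}\bigg)^{1/2},
  \qquad n=\lceil T_*/\eta\rceil,\qquad T=n\eta .
\]
Then~\eqref{eq:disc} gives $\Ren{2q}{\hpi_T}{\pi_T}\le\varepsilon/3$. By
the weak triangle inequality \cite[Proposition~11]{Mir17},
\[
  \Ren q{\hpi_T}\gamma\le\frac{q-1/2}{q-1}\Ren{2q}{\hpi_T}{\pi_T}
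  +\Ren{2q-1}{\pi_T}\gamma\le\varepsilon .
\]
The number of steps is
$n=\tilde O\big((LT_*)^{3/2}\sqrt{d/\varepsilon}\big)$, where
$LT_*=\tilde O(\kappa)$ in case~(a) and $LT_*=\tilde O(\kappa d)$ in
case~(b). The KL bound follows from $D_{\mathrm{KL}}\le D_q$. For the
remaining two distances, replace $\varepsilon$ by $\varepsilon^2/2$. Then
apply Pinsker's inequality, and Talagrand's inequality
$\rho\Wass_2^2\le2D_{\mathrm{KL}}$, which follows from the log-Sobolev
inequality~\cite{OV00}. \qed

\end{document}
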